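# $p$-adic Hilbert modular forms and reducibility of local Galois representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a totally real field in which $p$ is unramified and let $v\mid p$. We consider the completed cohomology of Shimura curves over $F$, at minimal level, localized at a residual representation which is generic at $v$. We prove that every $p$-adic Hecke eigenspace is topologically irreducible under $\mathrm{GL}_2(F_v)$ exactly when its Galois representation is irreducible at $v$, even if the reduction modulo $p$ is reducible. More precisely, the reducibility loci on the two sides agree over every finite coefficient ring. We deduce that every Hecke-stable subrepresentation of the cohomology is cut out by an ideal of the Hecke algebra, up to the $[F_v:\mathbb Q_p]$-th power of the Galois reducibility ideal.

## 1. Introduction

Let $F$ be a totally real field, $v$ a place above $p$, $L=F_v$ and $G=\mathrm{GL}_2(L)$. A $p$-adic system of Hecke eigenvalues $x$ in the completed cohomology of a tower of Shimura curves over $F$ gives two objects at $v$. One is a two-dimensional representation $\rho_x$ of $\mathrm{Gal}(\overline L/L)$. The other is an admissible unitary Banach representation $\Pi_x$ of $G$. If they are matched by a $p$-adic Langlands correspondence, one should be irreducible exactly when the other is. For $\mathrm{GL}_2$ over $\mathbb Q$ this comes from the work of Colmez, Emerton and Paškūnas ([Co], [Em2], [Pa]).

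Suppose now that $L$ is unramified of degree $f$ and that the reduction $\overline\rho$ of $\rho_x$ is generic. By [B1], [HW] and [Wa], the unit ball of $\Pi_x$ reduces to the mod $p$ eigenspace $\pi$, which is the local factor defined by Breuil and Diamond [BD]. If $\overline\rho$ is irreducible then so is $\pi$ ([B2, Thm. 3.105]), and hence so is $\Pi_x$.

The case that remains is the one treated in [BD], where $\overline\rho$ is reducible. There $\pi$ remembers the extension class of $\overline\rho$ ([BD]). It has two principal series constituents and at most $f-1$ supersingular ones ([HW] and [B2] for $f=2$, [B3] in general; see also [DLLM]). Does this filtration disappear in characteristic $0$ when $\rho_x$ is irreducible? The functor of ordinary parts controls subrepresentations which are principal series. But for $f\geq3$ a subrepresentation of $\pi$ and its quotient may both have supersingular constituents, and these have no explicit description. We show that the answer is nevertheless yes, at every point $x$.

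To state the results, let $\mathbb T$ be the localized Hecke algebra and $\rho_{\mathbb T}$ the deformation of $\overline\rho$ over it. Let $\mathcal V$ be the Galois multiplicity space in the cohomology with $p$-divisible coefficients and infinite level at $v$. It is a smooth $\mathbb T[G]$-module with $\mathcal V[\mathfrak m_{\mathbb T}]=\pi$. Our hypotheses are those of [B3] and are listed in §3.1. Let $\mathfrak r\subseteq\mathbb T$ be the ideal of the locus where $\rho_{\mathbb T}$ has a stable line (§3.2).

**Theorem 1.1.** *Let $x:\mathbb T\to\overline{\mathbb Z}_p$ be any continuous system of eigenvalues.*

(i) *$\Pi_x$ is absolutely topologically irreducible if and only if $\rho_x$ is absolutely irreducible.*

(ii) *If $\rho_x$ is reducible and non-split, then $\Pi_x$ has a unique irreducible closed subrepresentation, which is a unitary principal series. If $\rho_x$ is split, then $\Pi_x$ contains two non-isomorphic ones.*

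**Corollary 1.2.** *If $\rho_x$ is absolutely irreducible, every non-zero $G$-stable subspace of $\Pi_x$ is dense, and the lattice that integral cohomology induces on it reduces to the whole of $\pi$.*

This applies to the smooth local component of a classical eigenform, for instance whenever that component is supercuspidal. In [BD, §3.7] the reduction of such a lattice is embedded in $\pi$ in order to compute with a few vectors. The corollary says that this embedding is an isomorphism as soon as $\rho_x$ is irreducible.

Theorem 1.1 follows from an integral statement. For a finite local $\mathbb T$-algebra $A$, put $\rho_A=\rho_{\mathbb T}\otimes_{\mathbb T}A$ and $\pi_A=\mathrm{Hom}_{\mathbb T}(A,\mathcal V)$.

**Theorem 1.3.** *The following are equivalent:*

(a) *the $A$-module $\rho_A$ has a Galois-stable direct summand other than $0$ and itself;*

(b) *the $A$-module $\pi_A$ has a $G$-stable direct summand other than $0$ and itself.*

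It also controls all Hecke-stable subrepresentations of the cohomology.

**Theorem 1.4.** *For every $\mathbb T[G]$-submodule $\mathcal V'$ of $\mathcal V$ there is an ideal $\mathfrak a$ of $\mathbb T$ such that*
$$\mathcal V[\mathfrak a]\subseteq\mathcal V'\subseteq\mathcal V[\mathfrak r^f\mathfrak a].$$

We prove these results for the patched module as well. In particular, the patching construction (cf. [CEG]) attaches a topologically irreducible representation to every irreducible lift of $\overline\rho$ with the chosen determinant. We do not prove that $\pi$ is local, which is the question raised in [BD] and studied in [B5]. Nor do we determine the length of $\Pi_x$ when $\rho_x$ is reducible.

The proof uses the ordinary part of the Iwahori cohomology of $\pi$ in all degrees. Hida theory identifies it with an exterior algebra on $2f$ generators. Of these, $f$ correspond to varying the weight and $f$ to leaving the reducible locus. The use of a Koszul complex to compute the derived ordinary parts of $\pi$ itself is due to Hu and Wang [HW].

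The new point is that every subrepresentation $\pi'$ defines a subspace of this exterior algebra, with Poincaré polynomial
$$(1+X)^f\sum_{\ell\in\Sigma}\binom f\ell X^\ell$$
for a subset $\Sigma$ of $\{0,\dots,f\}$. So the supersingular constituents become visible in higher degrees. If $\pi'$ lifts along a deformation, its subspace must be stable under multiplication by the corresponding generators. The Poincaré polynomial allows this for the $f$ weight directions, but not for one more.

The local results are in §2. In §2.1 we recall the graded modules of [B3], and in §2.2 we use them to bound Iwahori cohomology. The Koszul complex appears in §2.3, the lifting criterion in §2.4 and the lattice of subrepresentations in §2.5. In §3 we check the local hypotheses for the patched module and deduce the theorems.

Throughout, $\mathbb F$ is a sufficiently large finite field of characteristic $p$, $\mathcal O=W(\mathbb F)$, and $(-)^\vee$ is the Pontryagin dual. We write $\varepsilon$ for the cyclotomic character and $\omega$ for its reduction. Uniformizers correspond to geometric Frobenius elements. Put $K=\mathrm{GL}_2(\mathcal O_L)$. Let $B$ be the upper triangular Borel subgroup of $G$ and write $B_0=B\cap K=T_0N_0$. Let $I(n)$, resp. $I_1(n)$, be the group of matrices in $K$ which are upper triangular, resp. upper unipotent, modulo $p^n$. Put $I=I(1)$ and $I_1=I_1(1)$. Let $Z_1$ be the centre of $I_1$, and let $H\cong I/I_1$ be the group of diagonal Teichmüller matrices.

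## 2. Local results

### 2.1. Preliminaries

Put $q=p^f$. Fix an embedding $\kappa_0:\mathbb F_q\hookrightarrow\mathbb F$ and put $\kappa_j=\kappa_0^{p^j}$ for $j\in\{0,\dots,f-1\}$, with indices read modulo $f$. Let $\alpha_j$ be the character $\mathrm{diag}(a,d)\mapsto\kappa_j(a/d)$ of $H$. We fix
$$\overline\rho\cong\begin{pmatrix}\xi_1&*\\0&\xi_2\end{pmatrix},\qquad \xi_1\xi_2^{-1}=\omega_f^{\sum_j(r_j+1)p^j}\ \text{ on inertia},$$
where $\omega_f$ is the fundamental character attached to $\kappa_0$ and
$$n_0\le r_j\le p-3-n_0,\qquad n_0=\max(12,2f+1).$$
If $\overline\rho$ is split, exchanging $\xi_1$ and $\xi_2$ replaces $r_j$ by $p-3-r_j$, so everything below applies to both orderings.

We recall some notation from [B3] and [B4]. There is a subset $J_{\overline\rho}\subseteq\{0,\dots,f-1\}$, called $Z(\overline\rho)$ in [BD], which is the whole set exactly when $\overline\rho$ is split. Let $\mathscr P$ be the set of tuples $\lambda=(\lambda_j(x_j))_j$ such that:

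* $\lambda_j\in\{x_j,\ x_j+1,\ x_j+2,\ p-3-x_j,\ p-2-x_j,\ p-1-x_j\}$;
* $\lambda_j\in x_j+\mathbb Z$ if and only if $\lambda_{j+1}\in\{x_{j+1},\ x_{j+1}+2,\ p-2-x_{j+1}\}$;
* if $\lambda_j\in\{x_j+2,\ p-3-x_j\}$ then $j\in J_{\overline\rho}$.

Let $\ell(\lambda)$ be the number of $j$ with $\lambda_j\in\{x_j+1,x_j+2,p-3-x_j\}$. Put $e(\lambda)=\frac12\sum_jp^j(r_j-\lambda_j(r_j))$ if $\lambda_{f-1}\in x_{f-1}+\mathbb Z$, and add $\frac{q-1}2$ to this expression otherwise. The characters
$$\chi_\lambda(\mathrm{diag}(a,d))=\kappa_0(a)^{\sum_jp^j\lambda_j(r_j)}\,\kappa_0(ad)^{e(\lambda)}\,\xi_2(ad)$$
of $H$ are pairwise distinct. We write $\chi_0$ for the one attached to $\lambda=(x_j)_j$. If $\overline\rho$ is split, the character attached to $(p-3-x_j)_j$ is the $\chi_0$ of the other ordering.

Let $\Lambda=\mathbb F[[I_1/Z_1]]$, filtered by the powers of its maximal ideal. Its graded ring is the tensor product over $j$ of the enveloping algebras $\mathbb F\langle y_j,z_j,h_j\rangle$, where $h_j=[y_j,z_j]$ is central ([B1, §5.3]). The group $H$ acts on $y_j$, $z_j$, $h_j$ by $\alpha_j$, $\alpha_j^{-1}$, $1$ respectively. Put
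$$C=\mathrm{gr}\,\Lambda/(h_0,\dots,h_{f-1})=\mathbb F[y_j,z_j:0\le j<f].$$

For $\lambda\in\mathscr P$, let $\mathfrak a(\lambda)=(t_0,\dots,t_{f-1})\subset C$, where
$$t_j=\begin{cases}z_j&\text{if }j\in J_{\overline\rho}\text{ and }\lambda_j\in\{x_j,\ p-3-x_j\},\\ y_j&\text{if }j\in J_{\overline\rho}\text{ and }\lambda_j\in\{x_j+2,\ p-1-x_j\},\\ y_jz_j&\text{otherwise.}\end{cases}$$
Let $J(\lambda)$ be the set of $j\notin J_{\overline\rho}$ with $\lambda_j\in\{x_j,p-1-x_j\}$. For such $j$, put $u_j=z_j$ if $\lambda_j=x_j$ and $u_j=y_j$ otherwise.

If $\ell<\ell(\lambda)$, put $\mathfrak a^\ell(\lambda)=C$. If $\ell\ge\ell(\lambda)$, let $\mathfrak a^\ell(\lambda)$ be generated by $\mathfrak a(\lambda)$ and all products of $\ell+1-\ell(\lambda)$ distinct elements $u_j$, $j\in J(\lambda)$. For $0\le\ell\le f$ we set
$$Q_\ell=\bigoplus_{\lambda\in\mathscr P}\chi_\lambda^{-1}\otimes\mathfrak a^{\ell-1}(\lambda)/\mathfrak a^{\ell}(\lambda).$$
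When $\overline\rho$ is split this is simply $\bigoplus_{\ell(\lambda)=\ell}\chi_\lambda^{-1}\otimes C/\mathfrak a(\lambda)$.

In all of §2, $\pi$ is an admissible smooth representation of $G$ over $\mathbb F$ with a central character and with the following two properties.

**(P1)** $\pi$ has length at most $f+1$, and its constituents are absolutely irreducible and pairwise non-isomorphic. It properly contains $\pi_0=\mathrm{Ind}_B^G(\xi_2\otimes\xi_1\omega^{-1})$. The $\chi_0$-eigenspace of $\pi^{I_1}$ is a line.

**(P2)** For each subrepresentation $\pi'$ there is a set $\Sigma=\Sigma(\pi')\subseteq\{0,\dots,f\}$ such that $\pi'^\vee$ and $(\pi/\pi')^\vee$ have good $H$-stable filtrations whose graded modules are successive extensions of the $Q_\ell$ for $\ell\in\Sigma$, respectively for $\ell\notin\Sigma$, each taken once. If $\overline\rho$ is non-split, $\Sigma$ is an initial segment. If $\overline\rho$ is split, $\pi'^{I_1}=\bigoplus_{\ell(\lambda)\in\Sigma}\chi_\lambda$.

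The line in (P1) is the ordinary part $\mathrm{Ord}_B(\pi_0)=\xi_1\omega^{-1}\otimes\xi_2$ of $\pi_0$ ([Em1]).

### 2.2. From graded modules to Iwahori cohomology

We bound the $\chi_0$-part of the cohomology of subrepresentations and quotients of $\pi$. The first lemma is a variant of [HW, Lem. 2.1].

**Lemma 2.2.1.** *If $\lambda\in\mathscr P$ and $\chi_\lambda=\chi_0\prod_j\alpha_j^{\epsilon_j}$ with $\epsilon_j\in\{0,\pm1\}$, then $\lambda_j=x_j+2\epsilon_j$ for all $j$.*

*Proof.* Restricting to the elements $\mathrm{diag}(a,a^{-1})$ gives
$$\sum_jp^j\lambda_j(r_j)\equiv\sum_jp^j(r_j+2\epsilon_j)\pmod{q-1}.$$
All digits lie between $1$ and $p-2$, so $\lambda_j(r_j)=r_j+2\epsilon_j$ for all $j$.

Restricting to the elements $\mathrm{diag}(1,d)$ gives $e(\lambda)\equiv-\sum_jp^j\epsilon_j \pmod{q-1}$. Hence the term $\frac{q-1}2$ is absent from $e(\lambda)$, that is, $\lambda_{f-1}\in x_{f-1}+\mathbb Z$.

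Finally, if $\lambda_j\in x_j+\mathbb Z$ then $\lambda_j=x_j+2\epsilon_j$ is $x_j$ or $x_j+2$, so $\lambda_{j-1}\in x_{j-1}+\mathbb Z$. We conclude by descending induction. ∎

For $\Sigma\subseteq\{0,\dots,f\}$, with complement $\Sigma^c$, put
$$P_\Sigma(X)=(1+X)^f\sum_{\ell\in\Sigma}\binom f\ell X^\ell .$$
Inequalities between polynomials are meant coefficient by coefficient.

**Proposition 2.2.2.** *Let $\pi'\subseteq\pi$ be a subrepresentation and $\Sigma=\Sigma(\pi')$. Then*
$$\sum_i\dim H^i(I/Z_1,\pi'\otimes\chi_0^{-1})\,X^i\le P_\Sigma(X),$$
*and the same holds for $\pi/\pi'$ with $\Sigma^c$ in place of $\Sigma$.*

*Proof.* For an admissible $\tau$, the dual of $H^i(I/Z_1,\tau\otimes\chi_0^{-1})$ is the $\chi_0^{-1}$-part of $\mathrm{Tor}_i^\Lambda(\mathbb F,\tau^\vee)$. Given a good $H$-stable filtration, a minimal graded free resolution of $\mathrm{gr}\,\tau^\vee$ lifts to a free resolution of $\tau^\vee$ ([LvO, Ch. I, §7]; this is also the method of [B3]). The lift can be made $H$-equivariant, as $p\nmid|H|$. So the multiplicity of a character in $\mathrm{Tor}_i^\Lambda(\mathbb F,\tau^\vee)$ is at most its multiplicity in $\mathrm{Tor}_i^{\mathrm{gr}\Lambda}(\mathbb F,\mathrm{gr}\,\tau^\vee)$.

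By (P2) it now suffices to bound the Poincaré polynomial of the $\chi_0^{-1}$-part of $\mathrm{Tor}^{\mathrm{gr}\Lambda}_\bullet(\mathbb F,Q_\ell)$ by $\binom f\ell X^\ell(1+X)^f$.

Sort the monomials of $C/\mathfrak a(\lambda)$ according to the set $J'$ of $j\in J(\lambda)$ for which $u_j$ divides them. This shows that $Q_\ell$ is the direct sum of the modules
$$\chi_\lambda^{-1}\otimes\Big(\prod_{j\in J'}u_j\Big)\cdot C/(t'_0,\dots,t'_{f-1}),\qquad J'\subseteq J(\lambda),\quad \ell(\lambda)+|J'|=\ell .$$
Here $t'_j=y_jz_j/u_j$ for $j\in J'$, $t'_j=u_j$ for $j\in J(\lambda)\setminus J'$, and $t'_j=t_j$ for $j\notin J(\lambda)$.

The Koszul complex of the $t'_j$ resolves such a module by twists of $C$. The Koszul complex of the central regular sequence $(h_j)_j$ resolves $C$ over $\mathrm{gr}\,\Lambda$. Write $\mathrm{wt}$ for the $H$-character of a monomial. The equivariant Poincaré polynomial of the Tor groups of this summand is then at most
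$$\chi_\lambda^{-1}(1+X)^f\prod_{j\in J'}\big(\mathrm{wt}(u_j)+X\big)\prod_{j\notin J'}\big(1+\mathrm{wt}(t'_j)X\big).\tag{1}$$

Each term of (1) has character $\chi_\lambda^{-1}\prod_j\alpha_j^{\epsilon_j}$, where $\epsilon_j\in\{0,\pm1\}$ comes from the $j$-th factor. Suppose this character is $\chi_0^{-1}$. By Lemma 2.2.1 there is $J\subseteq J_{\overline\rho}$ such that $(\lambda_j,\epsilon_j)=(x_j+2,1)$ for $j\in J$ and $(\lambda_j,\epsilon_j)=(x_j,0)$ for $j\notin J$. Then $\ell(\lambda)=|J|$, and $J(\lambda)$ is the complement of $J_{\overline\rho}$. The $j$-th factor of (1) is
$$1+\alpha_jX\ \ (j\in J),\qquad\alpha_j^{-1}+X\ \ (j\in J'),\qquad1+\alpha_j^{-1}X\ \ (j\notin J\cup J').$$
The contribution of the summand is therefore $X^{|J|+|J'|}(1+X)^f=X^\ell(1+X)^f$. The pairs $(J,J')$ correspond bijectively to the subsets $J\cup J'$ of cardinality $\ell$, and there are $\binom f\ell$ of them. ∎

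### 2.3. Ordinary cohomology and Koszul complexes

We show that these bounds are attained when $\pi$ comes from a patched module.

Put $t=\mathrm{diag}(p,1)$. Let $V$ be a smooth torsion $\mathcal O$-representation of $B/Z_1$. Let $U$ be the endomorphism of $H^i(B_0/Z_1,V)$ given by the action of $t$ followed by corestriction from $tB_0t^{-1}/Z_1$. As localization is exact, the groups
$$H^i_{\rm ord}(V)=H^i(B_0/Z_1,V)[U^{-1}]$$
form a cohomological functor.

Extend $\chi_0$ to a character of $B$ which is trivial on $t$ and on $\mathrm{diag}(p,p)$. For a smooth $\mathbb F$-representation $\tau$ of $G/Z_1$, put $\mathbf H^i(\tau)=H^i_{\rm ord}(\tau\otimes\chi_0^{-1})$. The next lemma is Hida's contraction argument.

**Lemma 2.3.1.** *If $\tau$ is admissible, then $\dim\mathbf H^i(\tau)\le\dim H^i(I/Z_1,\tau\otimes\chi_0^{-1})<\infty$.*

*Proof.* The space $H^i(B_0/Z_1,\tau\otimes\chi_0^{-1})$ is the increasing union of the images $X_n$ of $H^i(I(n)/Z_1,\tau\otimes\chi_0^{-1})$. The group $I'=tI(n+1)t^{-1}$ satisfies $I(n)=B_0I'$ and $B_0\cap I'=tB_0t^{-1}$. The double coset formula gives $UX_{n+1}\subseteq X_n$. Hence $X_1$ is $U$-stable and $\mathbf H^i(\tau)=X_1[U^{-1}]$. The space $H^i(I/Z_1,\tau\otimes\chi_0^{-1})$ is finite-dimensional because $\tau^\vee$ is finitely generated over the noetherian ring $\Lambda$. ∎

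Let $R$ be a power series ring over $\mathcal O$. Let $M$ be a compact $R$-module with a continuous $R$-linear action of $G$ and a central character trivial on $Z_1$. We assume:

**(M1)** $M$ is flat over $R$ and $M/\mathfrak m_RM\cong\pi^\vee$.

**(M2)** There are a power series ring $S$ over $\mathcal O$ with $\dim S=\dim R-2f$ and a local homomorphism $S\to R$ such that $M$ is finite projective over $S[[K/Z_1]]$.

Let $\Gamma=(T_0\cap I_1)/Z_1\cong\mathbb Z_p^f$ and $\mathbf R=R[[\Gamma]]$. The coinvariants $M_{N_0}$ are the inverse limit of the finite modules $(M/\mathfrak m_S^nM)_{I_1(n)}$, and the transpose of $U$ acts on each of these. Let $M^{\rm ord}$ be the direct summand of $M_{N_0}$ on which $U$ is invertible and $H$ acts by the Teichmüller lift of $\chi_0^{-1}$. It is an $\mathbf R$-module. We assume finally:

**(M3)** There are an ideal $\mathfrak j=(c_1,\dots,c_f)$ of $R$, generated by part of a regular system of parameters, and a continuous character $\theta:\Gamma\to(R/\mathfrak j)^\times$, such that $\mathbf R$ acts on $M^{\rm ord}$ through the map $\mathbf R\to R/\mathfrak j$ defined by $\theta$.

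Choose a basis $\gamma_1,\dots,\gamma_f$ of $\Gamma$ and lifts $\theta_j\in R$ of $\theta(\gamma_j)$, and put $s_j=\gamma_j-\theta_j$. Then $\mathbf R=R[[s_1,\dots,s_f]]$.

**Lemma 2.3.2.** *We have $M^{\rm ord}\cong\mathbf R/(c_1,\dots,c_f,s_1,\dots,s_f)$.*

*Proof.* By (M2), $M^{\rm ord}$ is a projective compact $S[[\Gamma]]$-module. Its fibre at the maximal ideal is dual to $\mathbf H^0((M/\mathfrak m_SM)^\vee)$, which is finite by Lemma 2.3.1. So it is finite free over $S[[\Gamma]]$.

Its fibre at the maximal ideal of $\mathbf R$ is dual to $\mathbf H^0(\pi)$, which is a line by (P1) and Lemma 2.3.1. Thus $M^{\rm ord}$ is a non-zero cyclic module over the regular ring $R/\mathfrak j$, of dimension $\dim S+f=\dim R/\mathfrak j$. It is therefore free of rank one. ∎

Let $\vartheta:B\to\mathbf R^\times$ be the character which lifts $\chi_0^{-1}$, is trivial on $t$ and $\mathrm{diag}(p,p)$, and is tautological on $\Gamma$. For a discrete $\mathbf R$-module $D$, put
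$$V(M,D)=\mathrm{Hom}_R^{\rm cont}(M,D),\qquad(b\phi)(m)=\vartheta(b)\,\phi(b^{-1}m)\quad(b\in B).$$
This is a smooth representation of $B/Z_1$, and $V(M,\mathbb F)=\pi\otimes\chi_0^{-1}$. It is exact in $D$ by (M1).

**Proposition 2.3.3.** *As a cohomological functor of $D$, $H^\bullet_{\rm ord}(V(M,D))$ is the cohomology of the complex $\big(\bigwedge^\bullet\mathbf R^{2f}\big)\otimes_{\mathbf R}D$ whose differential is exterior multiplication by $\sum_jc_je_j+\sum_js_je'_j$. Here $(e_j,e'_j)_j$ is the standard basis of $\mathbf R^{2f}$. In particular $\mathbf H^\bullet(\pi)=\bigwedge^\bullet\mathbb F^{2f}$.*

*Proof.* By construction, $H^0_{\rm ord}(V(M,D))=\mathrm{Hom}_{\mathbf R}(M^{\rm ord},D)$.

The representation $V(M,\mathbf R^\vee)$ is a direct limit of tensor products of $M^\vee$ with smooth representations of $B_0/Z_1$ on finite free $\mathcal O$-modules. By (M2), $M^\vee$ is injective for $B_0/Z_1$, so $V(M,\mathbf R^\vee)$ has no higher cohomology. Every $D$ embeds in a direct sum of copies of the injective module $\mathbf R^\vee$.

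Hence our cohomological functor is effaceable and equals $\mathrm{Ext}^\bullet_{\mathbf R}(M^{\rm ord},-)$. Now use Lemma 2.3.2 and the Koszul resolution. ∎

**Theorem 2.3.4.** *Let $\pi'\subseteq\pi$ be a subrepresentation and $\Sigma=\Sigma(\pi')$. For every $i$ the sequence*
$$0\to\mathbf H^i(\pi')\to\mathbf H^i(\pi)\to\mathbf H^i(\pi/\pi')\to0$$
*is exact. The Poincaré polynomials of $\mathbf H^\bullet(\pi')$ and $\mathbf H^\bullet(\pi/\pi')$ are $P_\Sigma$ and $P_{\Sigma^c}$.*

*Proof.* The sequence is exact in the middle. By Proposition 2.2.2 and Lemma 2.3.1, the Poincaré polynomials of the outer terms are at most $P_\Sigma$ and $P_{\Sigma^c}$. These two polynomials add up to $(1+X)^{2f}$, which is the Poincaré polynomial of the middle term. All the assertions follow. ∎

### 2.4. Lifting subrepresentations

We now determine when a subrepresentation of $\pi$ can survive in a deformation.

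Let $A$ be a finite local $R$-algebra with residue field $\mathbb F$. We say that $\pi'\subseteq\pi$ *lifts to $A$* if there is an exact sequence of compact $A[G]$-modules
$$0\to M''\to M\otimes_RA\to M'\to0\tag{2}$$
with $M'$ flat over $A$ and $(M'/\mathfrak m_AM')^\vee=\pi'$. Then $M''$ is also flat, and $(M''/\mathfrak m_AM'')^\vee=\pi/\pi'$.

The $A$-module $(M\otimes_RA)^\vee$ is injective. So a sequence (2) with $M'$ flat is the same thing as a $G$-stable submodule of $(M\otimes_RA)^\vee$ which is a direct summand over $A$.

**Proposition 2.4.1.** *If $\mathfrak jA=0$, then $\pi_0$ lifts to $A$. The lift can be taken to be a principal series, compatibly with passage to quotients of $A$.*

*Proof.* Put $V=\mathrm{Hom}^{\rm cont}_R(M,A^\vee)=(M\otimes_RA)^\vee$. By Lemma 2.3.2, the submodule $Y=\mathrm{Hom}_R(M^{\rm ord},A^\vee)$ of $V^{N_0}$ is isomorphic to $A^\vee$. It is stable under $T_0$ and the centre, and $U$ acts invertibly on it. So it is a subrepresentation of $\mathrm{Ord}_B(V)$.

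Let $\overline B$ be the opposite Borel subgroup. Since $\mathrm{Ind}_{\overline B}^G$ is left adjoint to $\mathrm{Ord}_B$ on admissible representations ([Em1, Thm. 4.4.6]), we get a map $\mathrm{Ind}_{\overline B}^GY\to V$. On $\mathfrak m_A$-torsion it is an isomorphism onto $\pi_0$, because $Y[\mathfrak m_A]=\mathrm{Ord}_B(\pi_0)$. So the map is injective. Its source is a direct sum of copies of $A^\vee$, so its image is a direct summand over $A$. The construction is functorial in $A$. ∎

The converse is the main local result.

**Theorem 2.4.2.** *Let $\pi'\ne0,\pi$ be a subrepresentation and $\Sigma=\Sigma(\pi')$. Assume that $0\in\Sigma$ or $f\notin\Sigma$. If $\pi'$ lifts to $A$, then $\mathfrak jA=0$.*

*Proof.* Suppose $\mathfrak jA\neq0$. A lift to $A$ gives a lift to every quotient of $A$. So we may assume that $\mathfrak jA=\mathbb F\epsilon$ has length one. Write the image of $c_j$ as $a_j\epsilon$ with $a_j\in\mathbb F$, and put $e=\sum_ja_je_j\in\mathbb F^{2f}$. The $f+1$ vectors $e,e'_1,\dots,e'_f$ are linearly independent.

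Put $\mathbf E=\bigwedge^\bullet\mathbb F^{2f}=\mathbf H^\bullet(\pi)$ and $W=\mathbf H^\bullet(\pi')$. By Theorem 2.3.4, $W$ is a graded subspace of $\mathbf E$.

(i) *The subspace $W$ is stable under exterior multiplication by $e,e'_1,\dots,e'_f$.*

Consider the finite local $\mathbf R$-algebra
$$A'=A[s_1,\dots,s_f]/(s_is_j,\ \mathfrak m_As_j)_{i,j}.$$
In it, the $c_j$ and $s_j$ generate the ideal $\mathfrak n=\mathbb F\epsilon\oplus\bigoplus_j\mathbb Fs_j$, which is killed by $\mathfrak m_{A'}$. Put $\overline A=A'/\mathfrak n$.

For a finite $A'$-module $D$, define $V(M',D)$ and $V(M'',D)$ by the same formula as $V(M,D)$. By flatness these functors are exact in $D$, and (2) gives an exact sequence
$$0\to V(M',D)\to V(M,D)\to V(M'',D)\to0.$$
Write $\lg$ for length. By dévissage,
$$\lg H^i_{\rm ord}(V(M',D))\le\lg(D)\dim\mathbf H^i(\pi'),\tag{3}$$
and likewise for $M''$ and $\pi/\pi'$.

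For $D=\overline A$ the differential in Proposition 2.3.3 is zero. Hence
$$\lg H^i_{\rm ord}(V(M,\overline A))=\lg(\overline A)\dim\mathbf H^i(\pi).$$
By Theorem 2.3.4, (3) must then be an equality for $D=\overline A$. Comparing with (3) for $D=\mathfrak m_{\overline A}$, we see that
$$H^i_{\rm ord}(V(M',\overline A))\to\mathbf H^i(\pi')=W^i$$
is surjective.

Let $w\in W^i$. Lift it to $H^i_{\rm ord}(V(M',\overline A))$ and apply the connecting map of $0\to\mathfrak n\to A'\to\overline A\to0$. The result lies in $W^{i+1}\otimes_{\mathbb F}\mathfrak n$. By Proposition 2.3.3, its image in $\mathbf E^{i+1}\otimes_{\mathbb F}\mathfrak n$ is
$$(e\wedge w)\otimes\epsilon+\sum_j(e'_j\wedge w)\otimes s_j .$$
Since $\epsilon,s_1,\dots,s_f$ is a basis of $\mathfrak n$, this proves (i).

(ii) *The case $f\notin\Sigma$.*

The set $\Sigma$ is non-empty because $\pi'\neq0$. Let $b\le f-1$ be its largest element. By Theorem 2.3.4, $W^{b+f}$ has dimension $\binom fb$ and $W^{b+f+1}=0$. By (i), $W^{b+f}$ is killed by $e,e'_1,\dots,e'_f$, so its elements are multiples of $e\wedge e'_1\wedge\dots\wedge e'_f$. Therefore
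$$\binom fb\le\binom{f-1}{b-1}.$$
This is false, since the left side exceeds the right by $\binom{f-1}b>0$.

(iii) *The case $0\in\Sigma$.*

The set $\Sigma^c$ is non-empty because $\pi'\ne\pi$. Let $a\ge1$ be its smallest element. By Theorem 2.3.4, $W^{a-1}=\mathbf E^{a-1}$ and $\mathbf E^a/W^a$ has dimension $\binom fa$. By (i), $W^a$ contains the degree $a$ part of the ideal generated by $e,e'_1,\dots,e'_f$. Therefore
$$\binom fa\le\binom{f-1}a .$$
This is false, since the left side exceeds the right by $\binom{f-1}{a-1}>0$. ∎

**Remark 2.4.3.** (i) If $\overline\rho$ is non-split, then $0\in\Sigma$ for every non-zero $\pi'$.

(ii) Suppose $\overline\rho$ is split and that our hypotheses hold for both orderings. Let $\mathfrak j'$ and $\Sigma'$ be the objects attached to the other ordering. By the last assertion of (P2),
$$0\in\Sigma'\iff f\in\Sigma,\qquad f\in\Sigma'\iff0\in\Sigma .$$
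Let $\pi'\ne0,\pi$ lift to $A$. Then $\mathfrak jA=0$ if $0\in\Sigma$, and $\mathfrak j'A=0$ if $0\notin\Sigma$.

(iii) In both cases, $0\in\Sigma$ implies $\pi_0\subseteq\pi'$, because $\pi'$ then contains the line in (P1).

### 2.5. The lattice of subrepresentations

We pass from flat subobjects to arbitrary ones. This step is formal. It uses Gabriel's duality as in [Pa], and matrices of ideals as in [BC, Ch. 1]. It needs only (M1) and the first sentence of (P1).

**Proposition 2.5.1.** *Let $\mathfrak r\subseteq R$ be an ideal such that $\mathfrak rA=0$ whenever a subrepresentation $\pi'\neq0,\pi$ lifts to $A$. For every $R[G]$-submodule $V'$ of $V=M^\vee$ there is an ideal $\mathfrak a$ of $R$ with $V[\mathfrak a]\subseteq V'\subseteq V[\mathfrak r^f\mathfrak a]$.*

*Proof.* Let $\tau_1,\dots,\tau_n$ be the constituents of $\pi$, so that $n\le f+1$. Consider the category of smooth $R[G]$-modules which are unions of submodules of finite length with constituents among the $\tau_i$. It is locally finite and contains $V$. Let $E_i$ be an injective hull of $\tau_i$ in it, and put $\Phi_i=\mathrm{Hom}(-,E_i)$. By [Ga, IV.4], $\Phi=\bigoplus_i\Phi_i$ is an anti-equivalence with the category of pseudocompact modules over $\mathrm{End}(\bigoplus_iE_i)$.

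For an open ideal $\mathfrak a$, exactness gives $\Phi_i(V[\mathfrak a])=\Phi_i(V)/\mathfrak a\Phi_i(V)$. The length of this $R$-module is the multiplicity of $\tau_i$ in $V[\mathfrak a]$, which is $\lg(R/\mathfrak a)$ by (M1). Hence $\Phi_i(V)$ is free of rank one over $R$, with its $\mathfrak m_R$-adic topology. We identify it with $R$.

The image of $\mathrm{Hom}(E_j,E_i)$ in $\mathrm{Hom}_R(\Phi_j(V),\Phi_i(V))=R$ is an ideal $\mathfrak c_{ij}$. These ideals satisfy $\mathfrak c_{ii}=R$ and $\mathfrak c_{ik}\mathfrak c_{kj}\subseteq\mathfrak c_{ij}$. The map $V'\mapsto\Phi(V/V')$ is an order-reversing bijection from submodules of $V$ to tuples of ideals $(\mathfrak b_i)$ with $\mathfrak c_{ij}\mathfrak b_j\subseteq\mathfrak b_i$. It sends $V[\mathfrak a]$ to $(\mathfrak a,\dots,\mathfrak a)$.

We claim that for every non-empty proper subset $\Theta$ of $\{1,\dots,n\}$,
$$\mathfrak r\subseteq\sum_{i\notin\Theta,\ k\in\Theta}\mathfrak c_{ik}.\tag{4}$$
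Let $\mathfrak c$ be a proper open ideal containing the right side, and put $A=R/\mathfrak c$. Take $\mathfrak b_i=R$ for $i\in\Theta$ and $\mathfrak b_i=\mathfrak c$ for $i\notin\Theta$. This tuple defines a non-zero proper submodule $V'$ of $V[\mathfrak c]$ such that $\Phi(V')$ is free over $A$. For finite $A$-modules $N$ we have
$$\Phi(\mathrm{Hom}_A(N,V'))=N\otimes_A\Phi(V').$$
So $V'$ is injective over $A$, and is a direct summand of $V[\mathfrak c]$. By hypothesis, $\mathfrak r\subseteq\mathfrak c$. As every ideal of $R$ is closed, (4) follows.

Fix $j$. We show by induction on $m\le n-1$ that
$$\mathfrak r^m\subseteq\sum_{\Theta\ni j,\ |\Theta|=m+1}\ \bigcap_{k\in\Theta}\mathfrak c_{kj}.$$
For $m=0$ this holds because $\mathfrak c_{jj}=R$. For the inductive step, use (4) and the inclusion
$$\mathfrak c_{ik}\cdot\bigcap_{k'\in\Theta}\mathfrak c_{k'j}\subseteq\bigcap_{k'\in\Theta\cup\{i\}}\mathfrak c_{k'j}\qquad(i\notin\Theta,\ k\in\Theta).$$
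Taking $m=n-1$ gives $\mathfrak r^f\subseteq\mathfrak c_{ij}$ for all $i,j$.

If $V'$ corresponds to $(\mathfrak b_i)$, put $\mathfrak a=\sum_j\mathfrak b_j$. Then $\mathfrak r^f\mathfrak a\subseteq\mathfrak b_i\subseteq\mathfrak a$ for all $i$, which is the assertion. ∎

## 3. Global results

### 3.1. Preliminaries

Let $F$ be totally real with $p$ unramified, and fix $v\mid p$. Let $D$ be a quaternion division algebra over $F$, split at the places above $p$ and at exactly one infinite place. Let $\overline r:\mathrm{Gal}(\overline F/F)\to\mathrm{GL}_2(\mathbb F)$ occur in the cohomology of the associated Shimura curves. We use the normalizations of [B3], and put $\overline\rho=\overline r^\vee|_{\mathrm{Gal}(\overline L/L)}$. We assume:

1. $\overline r$ is absolutely irreducible on $\mathrm{Gal}(\overline F/F(\sqrt[p]1))$.
2. At each $w\nmid p$ where $D$ or $\overline r$ ramifies, the framed deformation ring of $\overline r$ is formally smooth. At each $w\mid p$ with $w\ne v$, $\overline r$ is generic in the sense of [BP, Def. 11.7].
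3. $\overline\rho$ is $n_0$-generic in the sense of [B3, §1.3]. For reducible $\overline\rho$ this is the condition of §2.1.
4. The level $U^v$ and the coefficient system $\mathcal L$ away from $v$ are minimal ([BD, §3.3], [EGS, §6.5]). Thus each Serre weight in the $K$-socle of the mod $p$ eigenspace $\pi$ has multiplicity one.

We fix the central character to be the Teichmüller lift of the residual one. Let $\mathbb T$ be the Hecke algebra at infinite level at $v$, localized at $\overline r$, and let $r_{\mathbb T}$ be its Galois representation. Put
$$\mathcal V=\varinjlim_{U_v}\mathrm{Hom}_{\mathbb T[\mathrm{Gal}(\overline F/F)]}\big(r_{\mathbb T},\,H^1_{\text{ét}}(X_{U^vU_v,\overline F},\mathcal L\otimes\mathbb Q_p/\mathbb Z_p)_{\overline r}\big),$$
and let $\rho_{\mathbb T}$ be the restriction of the dual of $r_{\mathbb T}$ to $\mathrm{Gal}(\overline L/L)$.

We use two sets of known results.

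*Patching* ([DL, §6.2], [B1, §8], [HW, Thms. 1.1 and 1.5], [Wa, Thm. 6.3]). There are power series rings $S\to R$ over $\mathcal O$, a module $M$ satisfying (M1) and (M2), and a surjection $R\to\mathbb T$ with $M\otimes_R\mathbb T\cong\mathcal V^\vee$. The ring $R$ is a power series ring over the framed fixed-determinant deformation ring of $\overline\rho$. The resulting lift $\rho_R$ specializes to $\rho_{\mathbb T}$.

*Structure of $\pi$.* If $\overline\rho$ is irreducible, then $\pi$ is absolutely irreducible ([B3, Thm. 1.1.1]). If $\overline\rho$ is reducible, then $\pi$ satisfies (P1) and (P2), for both orderings when $\overline\rho$ is split. The references are as follows.

* (P1) is [B3, Thm. 1.1.1], together with $\pi^{I_1}=\bigoplus_{\lambda\in\mathscr P}\chi_\lambda$.
* Let $\overline\rho$ be non-split. By [B3, Cor. 4.4.6], recalled in [B4, §§1.1 and 6.1], each $\pi'$ determines an integer $-1\le i_0\le f$ such that, for the filtrations induced from $\pi^\vee$,
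$$\mathrm{gr}\,\pi'^\vee\cong\bigoplus_\lambda\chi_\lambda^{-1}\otimes C/\mathfrak a^{i_0}(\lambda),\qquad\mathrm{gr}\,(\pi/\pi')^\vee\cong\bigoplus_\lambda\chi_\lambda^{-1}\otimes\mathfrak a^{i_0}(\lambda)/\mathfrak a(\lambda).$$
This is (P2) with $\Sigma=\{0,\dots,i_0\}$.
* Let $\overline\rho$ be split. The set of $\lambda$ with $\chi_\lambda\subseteq\pi'^{I_1}$ is a union of fibres of $\ell$ ([BP, Thm. 15.4 and proof of Thm. 19.10], see [B3, §3.2]). Taking $I_1$-invariants is exact on subquotients of $\pi$ ([B3, Thm. 1.1.2]). Each subquotient $\tau$ satisfies $\mathrm{gr}\,\tau^\vee\cong\bigoplus_{\chi_\lambda\subseteq\tau^{I_1}}\chi_\lambda^{-1}\otimes C/\mathfrak a(\lambda)$ ([B3, Cor. 3.2.7(ii)]). This gives (P2).

All of this persists after a finite extension of $\mathbb F$, which we make without comment.

### 3.2. Deformations

It remains to check (M3). This is standard Hida theory; for non-split $\overline\rho$, compare [HW, §§6–8]. We assume here that $\overline\rho$ is reducible.

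**Lemma 3.2.1.** *There is an ideal $\mathfrak j\subset R$ such that, for every complete local $R$-algebra $A$, the line $\xi_1\subset\overline\rho$ lifts to a stable direct summand of $\rho_R\otimes_RA$ if and only if $\mathfrak jA=0$. It is generated by $f$ elements of a regular system of parameters.*

*Proof.* Choose $g_0$ with $\xi_1(g_0)\ne\xi_2(g_0)$ and diagonalize $\rho_R(g_0)$. A stable lift of the line must be the first eigenline. So we can take for $\mathfrak j$ the ideal generated by the lower left entries of $\rho_R$ in this basis.

Let $\mathfrak b^0\subset\mathrm{ad}^0\overline\rho$ be the subspace of upper triangular matrices. We have $\omega\ne1$ and $\xi_1\xi_2^{-1}\neq\omega^{\pm1}$. Hence $H^2$ vanishes for both $\mathfrak b^0$ and $\mathrm{ad}^0\overline\rho$, by local duality. By the Euler characteristic formula, the space of all lifts with fixed determinant is formally smooth of relative dimension $3(f+1)$. The space of lifts with a stable line above $\xi_1$ is formally smooth of relative dimension $1+2(f+1)$. The difference is $f$. ∎

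We put $\mathfrak r=\mathfrak j$ if $\overline\rho$ is non-split, $\mathfrak r=\mathfrak j\cap\mathfrak j'$ if it is split, and $\mathfrak r=R$ if it is irreducible. The ideal $\mathfrak r$ of the introduction is the image of this one in $\mathbb T$.

Let $\delta:\mathrm{Gal}(\overline L/L)\to(R/\mathfrak j)^\times$ be the character of the stable line. Define $\theta(\mathrm{diag}(a,1))=(\varepsilon\delta^{-1})(a)$ for $a\in1+p\mathcal O_L$.

**Proposition 3.2.2.** *The module $M$ satisfies (M3) for $\mathfrak j$ and $\theta$.*

*Proof.* Let $\mathfrak J$ be the kernel of $R[[\Gamma]]\to R/\mathfrak j$. For a Taylor–Wiles level $Q$, let $M_Q$ be the analogue of $\mathcal V^\vee$ at that level. By the construction of $M$, each finite module $(M/\mathfrak m_S^nM)_{I_1(n)}$ is a quotient of $(M_Q)_{I_1(n)}[[z]]$ for some $Q$, where $z$ denotes the framing variables. The quotient map is compatible with $R$, $T_0$ and $U$. So it suffices to show that $\mathfrak J$ kills the ordinary $\chi_0^{-1}$-part of $(M_Q)_{I_1(n)}[[z]]$.

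The module $(M_Q)_{I_1(n)}$ is finite free over $\mathcal O$. After extending scalars to $\overline{\mathbb Q}_p$, its dual is a sum of spaces $\pi_v^{I_1(n)}$, where $\pi_v$ is the component at $v$ of a classical eigenform of weight $2$. The Hecke algebra acts by scalars on each of these spaces, and $T_0$ acts semisimply.

Suppose such a space contains a $U$-eigenvector with unit eigenvalue on which $T_0$ acts by a lift $\eta_1\otimes\eta_2$ of $\chi_0$. Then the form is nearly ordinary at $v$. Its local Galois representation therefore has a stable line on which inertia acts by $\varepsilon\eta_1$. This goes back to [Wi] and [Hi], and follows from local-global compatibility at $v$ ([Sa]) and weak admissibility, as in the proof of [BD, Prop. 3.5.1].

This line reduces to $\xi_1$, since $\xi_1$ and $\xi_2$ differ on inertia. These properties do not depend on the framing. Hence $\mathfrak j$ acts by zero on the corresponding component of $(M_Q)_{I_1(n)}[[z]]$, and $\Gamma$ acts on it by $\theta$. Since the module is $\mathcal O$-torsion free, the proposition follows. ∎

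### 3.3. Main results

We prove the statements of the introduction with $(R,M^\vee)$ in place of $(\mathbb T,\mathcal V)$. The statements for $\mathbb T$ are the special case where the action of $R$ factors through $\mathbb T$.

*Proof of Theorem 1.3.* We may assume that $A$ has residue field $\mathbb F$. If $\overline\rho$ is irreducible then so is $\pi$, and both (a) and (b) are false.

Otherwise, by Lemma 3.2.1, (a) says that $\mathfrak jA=0$ or, in the split case, that $\mathfrak j'A=0$. Condition (b) says that some $\pi'\ne0,\pi$ lifts to $A$. So (a) implies (b) by Proposition 2.4.1, and (b) implies (a) by Theorem 2.4.2 and Remark 2.4.3. ∎

*Proof of Theorem 1.4.* By Theorem 1.3, the ideal $\mathfrak r$ satisfies the hypothesis of Proposition 2.5.1. ∎

*Proof of Theorem 1.1.* Let $x:R\to\mathcal O'$, where $\mathcal O'$ is the ring of integers of a finite extension $E'$ of $\mathcal O[1/p]$, with uniformizer $\varpi$. We may assume that its residue field is $\mathbb F$. Put $M_x=M\otimes_{R,x}\mathcal O'$, so that
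$$\Pi_x=\mathrm{Hom}^{\rm cont}_{\mathcal O'}(M_x,E').$$
By (M1), the unit ball of $\Pi_x$ reduces to $\pi$.

Let $\Pi'\neq0,\Pi_x$ be a closed subrepresentation. By duality it gives a $\varpi$-torsion free quotient of $M_x$ which is neither $0$ nor $M_x$. Its reduction $\pi'\subset\pi$ is therefore different from $0$ and $\pi$, and it lifts to $\mathcal O'/\varpi^n$ for every $n$. In particular $\overline\rho$ is reducible. By Theorem 2.4.2 and Remark 2.4.3:

$(*)$ if $0\in\Sigma(\pi')$ then $x(\mathfrak j)=0$; if $0\notin\Sigma(\pi')$ then $\overline\rho$ is split and $x(\mathfrak j')=0$.

In both cases $\rho_x$ is reducible.

Conversely, suppose $\rho_x$ is reducible, and choose the ordering so that $x(\mathfrak j)=0$. Apply Proposition 2.4.1 to $\mathcal O'/\varpi^n$ and pass to the limit. This gives a closed unitary principal series $\Pi_0\subset\Pi_x$ with reduction $\pi_0$. It is irreducible and proper. As $E'$ was arbitrary, this proves (i).

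If $\rho_x$ is split, the two orderings give two such principal series, and their reductions are not isomorphic.

If $\rho_x$ is reducible and non-split, the second alternative in $(*)$ cannot occur. By Remark 2.4.3(iii), $\pi_0$ then occurs in the reduction of every non-zero closed subrepresentation $\Pi'$. If $\Pi'$ did not contain $\Pi_0$, it would embed as a closed subrepresentation of $\Pi_x/\Pi_0$. But the reduction of $\Pi_x/\Pi_0$ does not involve $\pi_0$, by (P1), and the constituents of a reduction do not depend on the lattice ([Pa, Lem. 4.3]). So $\Pi'\supseteq\Pi_0$, which proves (ii). ∎

*Proof of Corollary 1.2.* A non-zero $G$-stable subspace $Y$ is dense by Theorem 1.1. Let $\Pi_x^0$ be the unit ball. Since $\varpi\Pi_x^0$ is open, the map $Y\cap\Pi_x^0\to\Pi_x^0/\varpi\Pi_x^0=\pi$ is surjective. Its kernel is $\varpi(Y\cap\Pi_x^0)$. ∎
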